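\documentclass[11pt,twoside,reqno]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{tikz-cd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}[lema]{Proposition}
\newtheorem{teo}[lema]{Theorem}
\newtheorem{preg}[lema]{Question}
\newtheorem{coro}[lema]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lema]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}

\title[Manifolds with prescribed self-equivalences]{Simply connected manifolds with a prescribed group of self-equivalences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every finite group is the group of self-homotopy equivalences of a closed simply connected smooth manifold. For finite groups, this solves the realization problem of D.W. Kahn within the class of simply connected finite complexes. The congruence subgroups of $\GL_r(\Z)$ of prime level $p\geq 5$ are realized in that class as well.
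\end{abstract}

\maketitle

\section{Introduction}

The problem of deciding which groups arise as groups of self-homotopy equivalences goes back to D.W. Kahn \cite{Kahn76}, and it appears in the problem lists \cite{Kahn90, Arkowitz}. Here we solve it for finite groups using simply connected finite complexes, and in fact closed manifolds.

For a simply connected space $X$, let $\E(X)$ be the group of homotopy classes of homotopy equivalences $X\to X$. Base points make no difference to this group.

\begin{preg}[Kahn's problem for finite groups and finite complexes]\label{KahnFinite}
Is every finite group isomorphic to $\E(X)$ for some simply connected finite complex $X$?
\end{preg}

Finite complexes with $\E(X)$ cyclic were constructed by Oka \cite{Oka} and Maruyama \cite{Maruyama}. The closest earlier result is due to Costoya and Viruel \cite{CV}, who realized every finite group by a rational space, which can be taken to be the rationalization $M_\Q$ of a closed manifold. A version for $p$-local spaces is given in \cite{Benkhalifa}. These localized spaces are not finite complexes, and in general the map $\E(M)\to\E(M_\Q)$ is neither injective nor surjective. If one allows a fundamental group and uses unbased maps, hyperbolic $3$-manifolds realize all finite groups \cite{Kojima}. To our knowledge Question \ref{KahnFinite} has remained open. By Corollary \ref{CoroKahn} the answer is yes, and $X$ can always be a closed smooth manifold of dimension $26$.

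For a simply connected finite complex, $\E(X)$ is commensurable with an arithmetic group \cite{Sullivan, Wilkerson}. The basic example is $\GL_r(\Z)$, which comes from a wedge of spheres. This suggests a second instance of Kahn's problem.

\begin{preg}\label{KahnCongruence}
Which subgroups of finite index of $\GL_r(\Z)$ are isomorphic to $\E(X)$ for some simply connected finite complex $X$?
\end{preg}

Theorem \ref{Congruence} gives a partial answer: all congruence subgroups of prime level $p\geq 5$ occur.

Our method comes from Sadofschi Costa's solution of a fixed point problem of Bing \cite{Sadofschi}. For an efficient presentation of a finite group $G$, he identifies the top homology of the presentation complex, modulo an integer, with torsion homology of $K(G,1)$. He then chooses $G$ so that no endomorphism acts there with trace $-1$. We tie the fundamental class of a rational homology sphere, in the same way, to a torsion class of a higher Eilenberg--MacLane space. This class has a cubic part, coming from cup products, and a quadratic part, coming from a Steenrod operation, and together they leave no unwanted symmetries. The class also lies just below a gap in homology, and this forces a self-map to be determined by its effect on homology. The use of Frucht's graphs in Kahn's problem is taken from \cite{CV}. Homology classes of Postnikov stages, together with surgery, were used by M\"ullner \cite{Mullner} to construct simply connected manifolds without self-maps of degree $-1$.

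\section{Bing forms}

Throughout, $p\geq 5$ is a prime and
$$m=2p-2,\qquad n=3m+2.$$
Thus $m\geq 8$ is the degree of the Steenrod operation $P^1$. We write $\beta$ for the mod $p$ Bockstein. Homology is integral unless coefficients are shown.

Let $V\neq 0$ be a finite-dimensional vector space over $\F_p$. By a \textit{form} on $V$ we mean a pair $\omega=(\varphi,B)$, where $B$ is a symmetric bilinear form and $\varphi$ is an alternating trilinear form such that $\varphi(x,-,-)\neq 0$ whenever $x\neq 0$. A linear map $\gamma:V\to V$ is a \textit{similarity with multiplier} $k\in\F_p$ if
$$\varphi(\gamma x,\gamma y,\gamma z)=k\,\varphi(x,y,z)\quad\text{and}\quad B(\gamma x,\gamma y)=k\,B(x,y)$$
for all $x,y,z$. If $k\neq 0$, then $\gamma$ is invertible. The similarities with multiplier $1$ make up the group $\Aut(\omega)$. The next definition is modelled on the Bing groups of \cite{Sadofschi}.

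\begin{defi}
A form is a \textit{Bing form} if none of its similarities has multiplier $-1$.
\end{defi}

We will use three classical facts.

\begin{itemize}
\item[(C)] (Cartan \cite{Cartan}) Let $\pi$ be a finite abelian $p$-group and $k\geq m$. The algebra $H^*(K(\pi,k);\F_p)$ is free graded commutative. If $\pi$ is elementary, its generators of degree less than $k+3m$ are obtained from a basis of $H^k$ by applying the operations
$$1,\ \beta,\ P^i,\ \beta P^i,\ P^i\beta,\ \beta P^i\beta\qquad (i=1,2).$$
These operations are a basis of the Steenrod algebra in degrees less than $3m$. For general $\pi$ the generators lie in the same degrees.
\item[(S)] (\cite[Chapter XIII]{Toda}) For $0<t\leq 2m+1$, the $p$-primary part of the stable stem $\pi_t^s$ is $\Z/p$ if $t=m-1$ or $t=2m-1$, and is zero otherwise. The generator for $t=m-1$ is detected by $P^1$.
\item[(U)] (Universal coefficients) If the $j$-th homology group of a space or a pair is a nonzero finite $p$-group, then its mod $p$ homology is nonzero in both degrees $j$ and $j+1$.
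\end{itemize}

Let $A$ be the dual space of $V$ and let $Y=K(A,m)$, so that $V=H^m(Y;\F_p)$. Homotopy classes of maps $g:Y\to Y$ correspond bijectively to linear maps $g^*:V\to V$. By (C), below degree $4m$ the reduced mod $p$ cohomology of $Y$ is concentrated in the three bands
\begin{equation}\label{bands}
[m,m+1],\qquad [2m,2m+2],\qquad [3m,3m+3].
\end{equation}
At the upper ends of the last two bands we have
\begin{align*}
H^{2m+2}(Y;\F_p)&=\Lambda^2V\oplus V, &&\text{spanned by } \beta x\,\beta y \text{ and } \beta P^1\beta x,\\
H^{n+1}(Y;\F_p)&=\Lambda^3V\oplus (V\otimes V), &&\text{spanned by } \beta x\,\beta y\,\beta z \text{ and } \beta x\cdot\beta P^1\beta y.
\end{align*}
The reduced homology groups of $Y$ are finite $p$-groups, so (U) gives
\begin{equation}\label{gaps}
H_j(Y)=0\quad\text{for } 0<j<4m,\quad j\notin\{m,\,2m,\,2m+1,\,3m,\,3m+1,\,n\}.
\end{equation}
In particular the connecting homomorphism $\delta:H_{j+1}(Y;\F_p)\to H_j(Y)$ is injective for $j=2m+1$ and $j=n$. We fix its sign so that $\langle c,\delta v\rangle=\langle\beta c,v\rangle$.

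Given a form $\omega$, define $w\in H_{n+1}(Y;\F_p)$ by
$$\langle \beta x\,\beta y\,\beta z,w\rangle=\varphi(x,y,z),\qquad \langle \beta x\cdot\beta P^1\beta y,w\rangle=B(x,y),$$
and let $\zeta=\delta w\in H_n(Y)$. Since $\delta$ is injective, $\zeta$ has order $p$, and for $g:Y\to Y$ and $k\in\Z$ we have
\begin{equation}\label{multiplier}
g_*\zeta=k\zeta\iff g^*\text{ is a similarity with multiplier } k \bmod p.
\end{equation}
For $x\in V$ let $w_x\in H_{2m+2}(Y;\F_p)$ be the functional $c\mapsto\langle xc,\zeta\rangle$. Then
\begin{equation}\label{slices}
\langle\beta y\,\beta z,w_x\rangle=\varphi(x,y,z),\qquad \langle\beta P^1\beta y,w_x\rangle=B(x,y).
\end{equation}
Hence $x\mapsto\delta w_x$ is injective. Its image will be called $W\subseteq H_{2m+1}(Y)$.

An \textit{efficient model} of $\omega$ is a closed, oriented, simply connected smooth $n$-manifold $M$ together with a map $i:M\to Y$, such that $i_*[M]=\zeta$, the map $i_*:H_m(M)\to H_m(Y)$ is an isomorphism, and $H_j(M)=0$ for $0<j\leq n/2$, $j\neq m$.

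\begin{lema}\label{Existence}
Every form has a stably parallelizable efficient model.
\begin{proof}
We first show that $\zeta$ survives in the Atiyah--Hirzebruch spectral sequence $\widetilde H_s(Y;\pi^s_t)\Rightarrow\widetilde\pi^s_{s+t}(Y)$. By (S), the only possible targets of a differential on $\zeta$ are $H_{2m+2}(Y;\F_p)$ and $H_{m+2}(Y;\F_p)$. The second group is zero by \eqref{bands}. Up to a unit, the differential into the first is reduction mod $p$ followed by the dual of $P^1$. So we need $\langle\beta P^1c,w\rangle=0$ for every $c\in H^{2m+2}(Y;\F_p)$. For $c=\beta P^1\beta x$ this holds because the Steenrod algebra is zero in degree $2m+3$. For $c=\beta x\,\beta y$ the Cartan formula gives
$$\langle\beta P^1c,w\rangle=\langle \beta P^1\beta x\cdot\beta y-\beta x\cdot\beta P^1\beta y,\,w\rangle=B(y,x)-B(x,y)=0.$$
By the Pontryagin--Thom construction there are a closed stably framed manifold $M$ and a map $i:M\to Y$ with $i_*[M]=\zeta$. As we have used reduced stable homotopy, $M$ itself is a framed boundary.

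Let $d=n/2=3p-2$. This number is odd and $m+2<d<2m-1$. After framed surgeries over $Y$ we may assume that $i$ is $d$-connected \cite[Theorem 1.2]{Wall}. Then $M$ is simply connected and $H_j(M)\cong H_j(Y)$ for $j<d$. The homotopy and homology groups of $Y$ vanish in degrees $d$ and $d+1$, so
$$\pi_d(M)\cong\pi_{d+1}(Y,M)\cong H_{d+1}(Y,M)\cong H_d(M).$$
This group is free by Poincar\'e duality, since $H_{d-1}(M)=0$. Its intersection form is skew-symmetric and unimodular, and the framing gives it a quadratic refinement $\mu$ with values in $\Z/2$ \cite[Theorem 5.2]{Wall}.

The Arf invariant of $\mu$ is zero. Indeed, if we forget the map $i$, we can make $M$ $(d-1)$-connected by framed surgeries on spheres of dimensions $m$ and $m+1$. These surgeries do not change $H_d$, and by general position they miss a family of immersed spheres representing a basis of $H_d$. Thus the Arf invariant of $\mu$ is the Kervaire invariant of a framed boundary, which vanishes \cite[\S 8]{KM}.

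We can therefore choose a symplectic basis $a_1,b_1,\ldots,a_l,b_l$ of $H_d(M)$ with $\mu(a_j)=0$ for all $j$, and do framed surgery on disjoint embedded spheres representing the $a_j$. This kills $H_d(M)$ and leaves the lower homology unchanged. Since $\pi_d(Y)=0$, the map $i$ extends over the trace of the surgeries. The resulting manifold is an efficient model.
\end{proof}
\end{lema}

Let $M$ be an efficient model of $\omega$. By Poincar\'e duality its nonzero reduced homology groups are
$$H_m(M)\cong A,\qquad H_{2m+1}(M)\cong \mathrm{Ext}(A,\Z)\cong V,\qquad H_n(M)\cong\Z.$$
Duality also identifies $H_{2m+2}(M;\F_p)$ with $H^m(M;\F_p)=V$, and $i_*$ sends the class dual to $x$ to $w_x$. Since $\delta:H_{2m+2}(M;\F_p)\to H_{2m+1}(M)$ is bijective, $i_*$ maps $H_{2m+1}(M)$ isomorphically onto $W$.

Up to homotopy we can write $M=K\cup_\alpha e^n$, where $K$ is a finite complex with cells only in dimensions $0$, $m$, $m+1$, $2m+1$ and $2m+2$ \cite[Proposition 4C.1]{Hatcher}, and we can regard $i$ as the inclusion of a subcomplex. To compute homotopy groups of $K$ we need the following version of the Hurewicz theorem.

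\begin{lema}\label{Hurewicz}
Let $(Z,K)$ be a $(c-1)$-connected CW pair with $c\geq m$, such that the groups $H_j(Z,K)$ are finite $p$-groups. Then $\pi_j(Z,K)\to H_j(Z,K)$ is an isomorphism for $j\leq c+m-2$.
\begin{proof}
Since $K$ is $(m-1)$-connected, $\pi_j(Z,K)\cong\pi_j(Z/K)$ in this range \cite[Proposition 4.28]{Hatcher}. These groups are stable, because $c+m-2\leq 2c-2$. By (S), the groups $\widetilde H_s(Z/K;\pi^s_t)$ with $t>0$ vanish for $s+t\leq c+m-2$. The claim follows from the Atiyah--Hirzebruch spectral sequence.
\end{proof}
\end{lema}

For $j>m$ consider the homomorphism
$$h_j:\pi_j(K)\cong\pi_{j+1}(Y,K)\longrightarrow H_{j+1}(Y,K).$$
Every self-map of $K$ extends to $Y$, and $h_j$ is natural with respect to such maps of pairs. The homology of $K$ injects into that of $Y$, so $H_j(Y,K)=H_j(Y)/H_j(K)$ for all $j$.

\begin{lema}\label{Groups}
The following hold.
\begin{enumerate}
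\item[(a)] $\pi_j(Y,K)=0$ for $j\leq 3m-2$, $j\neq 2m,2m+1$. Moreover $h_{2m}$ is an isomorphism $\pi_{2m}(K)\to H_{2m+1}(Y)/W$.
\item[(b)] $\pi_n(K)=0$, and $h_{n-1}:\pi_{n-1}(K)\to H_n(Y)$ is injective.
\end{enumerate}
\begin{proof}
By \eqref{gaps}, $H_j(Y,K)=0$ for $j<3m$, $j\neq 2m,2m+1$. So (a) follows from Lemma \ref{Hurewicz} with $c=2m$.

For (b), let $Z$ be obtained from $K$ by attaching cells of dimension at least $3m-1$ so as to kill $\pi_j$ for all $j\geq 3m-2$. By (a), $Z$ has homotopy groups only in degrees $m$, $2m-1$ and $2m$. They are finite $p$-groups, and hence so are the reduced homology groups of $Z$. We have $n+1\leq 4m-3$, so Lemma \ref{Hurewicz} with $c=3m-1$ gives
$$\pi_{n-1}(K)\cong H_n(Z),\qquad \pi_n(K)\cong H_{n+1}(Z).$$
The inclusion of $K$ extends to a map $Z\to Y$, and $h_{n-1}$ corresponds to the induced map $H_n(Z)\to H_n(Y)$. Since $H_{n+1}(Y)=0$, it is enough to prove that $H_{n+1}(Y,Z)=H_{n+2}(Y,Z)=0$. By (U), this will follow from $H_{n+2}(Y,Z;\F_p)=0$.

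The homotopy fibre $F$ of $Z\to Y$ has homotopy groups only in degrees $2m-1$ and $2m$. By (C) and the Serre spectral sequence, below degree $4m-2$ its reduced mod $p$ homology is concentrated in
$$[2m-1,2m+1]\cup[3m-1,3m+2].$$
The relative Serre spectral sequence computes $H_{n+2}(Y,Z;\F_p)$ from the groups $H_s(Y;\F_p)\otimes\widetilde H_t(F;\F_p)$ with $s+t=3m+3$. A nonzero term has $t\geq 2m-1$, so $s\leq m+4<2m$, and then $s\in\{0,m,m+1\}$ by \eqref{bands}. The corresponding values of $t$ are $3m+3$, $2m+3$ and $2m+2$. In these degrees $\widetilde H_t(F;\F_p)=0$.
\end{proof}
\end{lema}

\begin{lema}\label{Skeleton}
Extension to $Y$ gives a bijection from $[K,K]$ onto the set of homotopy classes of maps $g:Y\to Y$ such that $g_*W\subseteq W$.
\begin{proof}
An extension of a self-map of $K$ preserves $W=H_{2m+1}(K)$. Conversely suppose that $g_*W\subseteq W$. We deform $g|_K$ into $K$. By Lemma \ref{Groups}(a) this can be done on the $(m+1)$-skeleton $K'$. Each $(2m+1)$-cell of $K$ then defines an element of $\pi_{2m+1}(Y,K)\cong H_{2m+1}(Y)/W$. This element lies in the image of $H_{2m+1}(K,K')\cong H_{2m+1}(K)=W$ under $g_*$, so it is zero, and the cell can be deformed into $K$ relative to its boundary. The same holds for the remaining cells, because $\pi_{2m+2}(Y,K)=0$.

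Now suppose that two self-maps of $K$ are homotopic in $Y$. The cells of $K\times I$ outside $K\times\partial I$ have dimensions $1$, $m+1$, $m+2$, $2m+2$ and $2m+3$. The groups $\pi_j(Y,K)$ vanish in these degrees, so the homotopy can be deformed into $K$ relative to its ends.
\end{proof}
\end{lema}

\begin{teo}\label{BingForms}
Let $M$ be an efficient model of a Bing form $\omega$. Then $\E(M)\cong\Aut(\omega)$. Moreover every self-map of $M$ has a fixed point.
\begin{proof}
A map $f:M\to M$ extends to a map $g:Y\to Y$, and we get a commutative diagram
\begin{center}\begin{tikzcd}
H_n(M)\otimes\F_p\arrow{d}[swap]{\deg f}\arrow[hook]{r}{i_*} & H_n(Y)\arrow{d}{g_*} \\
H_n(M)\otimes\F_p\arrow[hook]{r}[swap]{i_*} & H_n(Y)
\end{tikzcd}\end{center}
whose rows send the fundamental class to $\zeta$. By \eqref{multiplier}, $f^*:V\to V$ is a similarity with multiplier $\deg f \bmod p$. As $\omega$ is a Bing form, $\deg f\neq -1$. The Lefschetz number of $f$ is $1+\deg f\neq 0$, so $f$ has a fixed point. Also, every homotopy equivalence has degree $1$, and therefore $f\mapsto(f^*)^{-1}$ defines a homomorphism $\E(M)\to\Aut(\omega)$.

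To prove that it is surjective, take $g:Y\to Y$ with $g^*\in\Aut(\omega)$. Then $g_*\zeta=\zeta$, and $g_*w_{g^*x}=w_x$ by \eqref{slices}. So $g_*W=W$, and by Lemma \ref{Skeleton} we may assume that $g$ restricts to a map $u:K\to K$. This map is a homology isomorphism. With the top cell suitably oriented, $h_{n-1}(\alpha)=i_*[M]=\zeta$. Hence
$$h_{n-1}(u_*\alpha)=g_*\zeta=h_{n-1}(\alpha),$$
and $u_*\alpha=\alpha$ by Lemma \ref{Groups}(b). Thus $u$ extends to a map $M\to M$ of degree $1$. By Whitehead's theorem this is a homotopy equivalence, and it induces $g^*$ on $V$.

To prove injectivity, let $f$ be a cellular self-equivalence inducing the identity on $V$. By Lemma \ref{Skeleton} we may assume that $f|_K$ is the identity. On the top cell, $f$ differs from the identity by an element of $\pi_n(M)$ whose image in $\pi_n(M,K)\cong\Z$ is $\deg f-1=0$. Since $\pi_n(K)=0$, this element is zero, and $f$ is homotopic to the identity.
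\end{proof}
\end{teo}

We now construct Bing forms. Let $\Gamma$ be a finite connected simple graph with vertex set $J$, where $|J|\geq 2$. Let $L$ be the field with $p^3$ elements, let $\Tr:L\to\F_p$ be the trace, and fix $\theta\in L\smallsetminus\F_p$ and a nonzero alternating $\F_p$-trilinear form $D$ on $L$. On $V=\bigoplus_{j\in J}V_j$, where each $V_j$ is a copy of $L$, define
\begin{align*}
\varphi(x,y,z)&=\sum_{j\in J}D(x_j,y_j,z_j),\\
B(x,y)&=\sum_{j\in J}\Tr(x_jy_j)+\sum_{j\sim l}\Tr(\theta x_jy_l).
\end{align*}
The last sum runs over the ordered pairs of adjacent vertices. Then $\omega_\Gamma=(\varphi,B)$ is a form, and $\Aut(\Gamma)$ embeds in $\Aut(\omega_\Gamma)$ by permuting coordinates.

\begin{prop}\label{GraphIsBing}
Suppose that $\gamma,\gamma'\in\GL(V)$ satisfy
\begin{equation}\label{pair}
\varphi(\gamma'x,\gamma y,\gamma z)=\varphi(x,y,z),\qquad B(\gamma'x,\gamma y)=B(x,y)
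\end{equation}
for all $x,y,z$. Then $\gamma'=\gamma\in\Aut(\Gamma)$. In particular $\omega_\Gamma$ is a Bing form and $\Aut(\omega_\Gamma)=\Aut(\Gamma)$.
\begin{proof}
The rank of $\varphi(x,-,-)$ is twice the number of nonzero coordinates $x_j$. By \eqref{pair}, $\gamma'$ preserves this rank, so it preserves $\bigcup_jV_j$. A subspace contained in this union lies in a single summand. Hence $\gamma'V_j=V_{\sigma(j)}$ for a permutation $\sigma$ of $J$. Since
$$\bigoplus_{l\neq j}V_l=\{y:\varphi(V_j,y,V)=0\},$$
$\gamma$ maps this subspace onto $\bigoplus_{l\neq\sigma(j)}V_l$. Taking intersections gives $\gamma V_j=V_{\sigma(j)}$.

Let $\gamma_j,\gamma_j':L\to L$ be the restrictions of $\gamma,\gamma'$ to $V_j$, and put $d_j=\det\gamma_j\in\F_p^\times$. The first equation in \eqref{pair} gives $\gamma'_j=d_j^{-1}\gamma_j$. The second, restricted to $V_j\times V_j$, then gives $\gamma_j^\dagger\gamma_j=d_j$, where $\dagger$ denotes the adjoint for the nondegenerate pairing $\Tr(xy)$. Taking determinants we get $d_j^2=d_j^3$. So $d_j=1$, $\gamma'=\gamma$ and $\gamma_j^\dagger=\gamma_j^{-1}$.

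Distinct vertices $j,l$ are adjacent if and only if $B(V_j,V_l)\neq 0$, so $\sigma\in\Aut(\Gamma)$. Given $j$, choose a neighbour $l$. The second equation on $V_j\times V_l$ says that $\gamma_j^\dagger\theta\gamma_l=\theta$, that is, $\theta\gamma_l=\gamma_j\theta$. By symmetry $\theta\gamma_j=\gamma_l\theta$. It follows that $\gamma_j$ commutes with $\theta^2$. As $\theta$ has degree $3$ over $\F_p$, its square also generates $L$, so $\gamma_j$ is multiplication by some $\lambda\in L$. Such a map is self-adjoint, whence $\lambda=\pm1$, and $d_j=1$ forces $\lambda=1$. Thus $\gamma=\sigma$.

For the last assertion, let $\gamma$ be a similarity with multiplier $k\neq 0$. Then \eqref{pair} holds with $\gamma'=k^{-1}\gamma$, so $k=1$ and $\gamma\in\Aut(\Gamma)$.
\end{proof}
\end{prop}

We recall Frucht's theorem, in the version that its usual proof provides.

\begin{teo}[Frucht \cite{Frucht}]\label{Frucht}
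For every finite group $G$ there are arbitrarily large finite connected simple graphs $\Gamma$ such that $\Aut(\Gamma)$ is isomorphic to $G$ and acts freely on the vertices.
\end{teo}

For $G=\{1,s_1,\ldots,s_l\}$ with $l\geq 1$, join each $g\in G$ to each $gs_j$ by a new path $g,a,b,gs_j$, and hang paths of lengths $N+2j$ and $N+2j+1$ from $a$ and $b$. Here $N$ is any positive integer. For the trivial group, take three paths of different lengths with a common endpoint.

Lemma \ref{Existence}, Theorems \ref{BingForms} and \ref{Frucht}, and Proposition \ref{GraphIsBing} together answer Question \ref{KahnFinite}. Graphs with different numbers of vertices give manifolds with different groups $H_m$, so we obtain:

\begin{coro}\label{CoroKahn}
Let $G$ be a finite group and $p\geq 5$ a prime. There are infinitely many homotopy types of closed $(2p-3)$-connected smooth manifolds $M$ of dimension $6p-4$ with $\E(M)\cong G$. These manifolds can be chosen to be stably parallelizable rational homology spheres with the fixed point property.
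\end{coro}

Taking $p=5$ and $G$ trivial gives:

\begin{coro}
There is a closed $7$-connected smooth $26$-manifold on which every self-homotopy equivalence is homotopic to the identity.
\end{coro}

For Question \ref{KahnCongruence} we attach $r$ cells to $K$ in place of the top cell of $M$, and again compare their homology modulo $p$ with the homology of $Y$.

\begin{teo}\label{Congruence}
Let $p\geq 5$ be a prime, $G$ a finite group and $\rho:G\to\GL_r(\F_p)$ a homomorphism. There is a simply connected finite complex $X$ with
$$\E(X)\cong\{(g,a)\in G\times\GL_r(\Z):\ a\equiv\rho(g)\bmod p\}.$$
In particular, every subgroup of $\GL_r(\Z)$ containing the kernel of reduction modulo $p$ is realized.
\begin{proof}
Take $\Gamma$ as in Theorem \ref{Frucht}, with at least $r|G|$ vertices, and let $K$ be the complex associated above with an efficient model of $\omega_\Gamma$. If a self-equivalence $g$ of $Y$ preserves $W$, define $\gamma'\in\GL(V)$ by $g_*w_{\gamma'x}=w_x$. By \eqref{slices}, the maps $\gamma=g^*$ and $\gamma'$ satisfy \eqref{pair}. So Lemma \ref{Skeleton} and Proposition \ref{GraphIsBing} show that $\E(K)\cong G$.

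The group $G$ acts on $\pi_{2m}(K)\cong H_{2m+1}(Y)/W$. The elements of $H_{2m+2}(Y;\F_p)$ that vanish on all the products $\beta y\,\beta z$ make up a $G$-submodule isomorphic to $A$. By \eqref{slices} it contains no nonzero $w_x$, so $\delta$ embeds it in $\pi_{2m}(K)$. Now $A$ is a free $\F_p[G]$-module of rank at least $r$. Any $r$-dimensional module embeds in $\F_p[G]^r$, since its dual is a quotient of this self-dual module. Hence there are $\alpha_1,\ldots,\alpha_r\in\pi_{2m}(K)$ which are an $\F_p$-basis of a submodule on which $G$ acts through $\rho$. Let $X$ be obtained by attaching $(2m+1)$-cells to $K$ along these classes.

By homotopy excision, $\pi_{2m+1}(X,K)\cong\Z^r$ and $\pi_{2m+2}(X,K)\cong(\Z/2)^r$. The groups $H^{2m+1}(K;\Z^r)$ and $H^{2m+2}(K;(\Z/2)^r)$ vanish, so by obstruction theory every self-map of $X$ is homotopic to one that preserves $K$. Note that $H_m(X)=H_m(K)$ and that $H_{2m+1}(K)$ is the torsion subgroup of $H_{2m+1}(X)$, with quotient $H_{2m+1}(X,K)\cong\Z^r$. Therefore the action on homology of a self-equivalence of $X$ determines an element $g\in\E(K)=G$ and a matrix $a\in\GL_r(\Z)$. The boundary map $\pi_{2m+1}(X,K)\to\pi_{2m}(K)$ sends the standard basis to $\alpha_1,\ldots,\alpha_r$, so by naturality $a\equiv\rho(g)\bmod p$.

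Conversely, if $a\equiv\rho(g)\bmod p$, then $g$ extends over the new cells to a map inducing $a$, and this map is a homology isomorphism. Finally, suppose that a self-equivalence $f$ has $(g,a)=(1,1)$. We may assume that $f|_K$ is the identity. On each new cell, $f$ differs from the identity by an element of $\pi_{2m+1}(X)$ with zero image in $\pi_{2m+1}(X,K)$. By Lemma \ref{Groups}(a), $\pi_{2m+1}(K)\cong\pi_{2m+2}(Y,K)=0$. So these elements vanish and $f$ is homotopic to the identity.
\end{proof}
\end{teo}

\end{document}
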